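\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}

\title{Integer Feasibility of Randomly Oriented Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in a random orientation, the integer feasibility of an arbitrary convex body is decided by its volume, up to a universal constant dilation. For every convex body $K\subseteq\R^n$ and a uniformly random orthogonal matrix $U$, with probability at least $1-24n^2\,22^n/\vol(K)$, every translate of $UK$ contains an integer point. If $\vol(K)\le 2^{-n}$, only an exponentially small fraction of translates do. Chandrasekaran and Vempala proved a constant-factor transition for polytopes with independent random facets tangent to a ball. We need no assumption on the shape of the body, its number of facets or its inscribed ball.

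More generally, for every lattice, a randomly oriented convex body has covering radius at most $4+2\pi+o(1)$ times that of the Euclidean ball of the same volume, with high probability. We also prove versions for small random perturbations and for $0/1$ points.

The proofs rest on a new Fourier criterion for lattice covering that makes no assumption on the low frequencies. It follows from the fact that the product of two band-limited functions cannot be too small everywhere.
\end{abstract}

\section{Introduction}
The integer feasibility problem asks whether a given convex set in $\R^n$ contains a point of $\Z^n$. It is NP-hard even for polytopes \cite{Karp}, so one looks for geometric conditions that are easy to test and that force the answer. Volume is the first candidate: averaged over translations, the number of integer points in a body equals its volume. In the worst case this guarantees nothing, since a body of any volume fits strictly between the hyperplanes $x_1=0$ and $x_1=1$. A condition that always works is to contain a Euclidean ball of radius $\sqrt n/2$.

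Chandrasekaran and Vempala \cite{CV} showed that random instances need a much smaller ball. They considered polytopes cut out by $m$ independent random hyperplanes tangent to a ball of radius $R$. For $1000n\le m\le 2^{O(\sqrt n)}$, they located the transition to feasibility at $R=\Theta(\sqrt{\log(m/n)})$ and gave an efficient algorithm above it. Their argument controls the constraints one at a time. It does not cover nonlinear constraints, nor thin bodies such as those defined by approximate equations, whose inscribed balls can be exponentially small.

\medskip\noindent{\bf Model.}
An adversary chooses a convex body $K\subseteq\R^n$, that is, a compact convex set with nonempty interior. A matrix $U$ is then drawn from the Haar measure on the orthogonal group. After seeing $U$, the adversary chooses a center $x_0\in\R^n$. The instance is $x_0+UK$. It is integer feasible for every center exactly when $UK+\Z^n=\R^n$.

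Every random convex body with a rotation-invariant law is a mixture of such instances. This includes the polytopes of \cite{CV}, and more generally those with a Gaussian constraint matrix and any fixed right-hand side.

\medskip\noindent{\bf Contributions.}
We show that every convex body passes from infeasibility to feasibility when $\vol(K)^{1/n}$ is a constant. Equivalently, a randomly oriented body need not \emph{contain} a ball of radius $\Theta(\sqrt n)$; it is enough to have the \emph{volume} of one. The same comparison with the ball holds for every lattice. Since volume can be estimated in polynomial time, so can the threshold, to within a constant factor. Unlike \cite{CV}, we do not give an efficient algorithm for finding the integer point.

\subsection{Results}
Throughout, $n\ge2$. We begin with the integer lattice.

\begin{theorem}\label{thm:main}
Let $K\subseteq\R^n$ be any convex body. Then,
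\begin{enumerate}
\item with probability at least $1-24n^2\,22^n/\vol(K)$, the body $x_0+UK$ contains an integer point for all $x_0\in\R^n$ simultaneously, and
\item for every $U$, the centers $x_0\in[0,1)^n$ for which $x_0+UK$ contains an integer point have measure at most $\vol(K)$.
\end{enumerate}
\end{theorem}

\noindent Remarks.
\begin{enumerate}
\item The constant $22$ cannot be replaced by anything below $\sqrt{\pi e/2}\approx2.07$. In each dimension, the decay $1/\vol(K)$ of the failure probability is best possible. See Section \ref{sec:lower}.
\item Every polyhedron with $m\ge n$ constraints that contains a ball of radius $30\sqrt{\log(2m/n)}$ contains a convex body of volume $26^n$ (Lemma \ref{lem:facets}). So the existence part of the theorem of \cite{CV} holds for all $m$, and for arbitrarily dependent facets that share one random rotation.
\end{enumerate}

Theorem \ref{thm:main} is a special case of a comparison with the Euclidean ball. Let $B$ be the unit ball and $v_n=\vol(B)$. The \emph{volume radius} of $K$ is $(\vol(K)/v_n)^{1/n}$. For a full-rank lattice $\Lambda$, the \emph{covering radius} of $K$ is
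\[
\mu(K,\Lambda):=\min\{t>0: tK+\Lambda=\R^n\}.
\]

\begin{theorem}\label{thm:lattice}
Let $\Lambda\subseteq\R^n$ be any full-rank lattice, let $\mu=\mu(B,\Lambda)$, and let $K$ be any convex body of volume radius $r$.
\begin{enumerate}
\item For a uniformly random orthogonal matrix $U$,
\[
\Pr\left(UK+\Lambda\ne\R^n\right)\le 24n^2\left(\frac{(4+2\pi)\mu}{r}\right)^n.
\]
\item Let $0<\tau\le1/6$ and $L=I+\tau G/\sqrt n$, where $G$ has i.i.d.\ $N(0,1)$ entries. Then
\[
\Pr\left(LK+\Lambda\ne\R^n\right)\le e^{-n/2}+24n^2\left(\frac{17\mu}{\tau r}\right)^n.
\]
\end{enumerate}
\end{theorem}

The ball covers space exactly when $r\ge\mu$. Thus, in random orientation, no body is harder to cover with than the ball of equal volume, up to the factor $4+2\pi+o(1)$. Part 2 is a smoothed version, and its dependence on $\tau$ is optimal for $\tau\ge2^{-n}$ (Section \ref{sec:lower}). Taking $\Lambda=\Z^k\times\epsilon\Z^{n-k}$ with $\epsilon$ small shows that volume radius $6\sqrt k$ suffices for a mixed-integer program with $k\ge1$ integer variables.

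The open questions of \cite{CV} include computing sufficient radii for general families of instances, and optimizing over random polytopes. The following consequence bears on both.

\begin{corollary}\label{cor:apps}
Let $K$ be a convex body and $\epsilon=25\vol(K)^{-1/n}$. With probability at least $1-24n^2(0.88)^n$, we have $\epsilon/25\le\mu(UK,\Z^n)\le\epsilon$. If $\epsilon\le1$, then on the same event every translate $Q$ of $UK$ satisfies
\[
(1-\epsilon)^n\vol(K)\le|Q\cap\Z^n|\le(1+\epsilon)^n\vol(K)
\]
and, for every linear objective $\ell$,
\[
\max_{Q}\ell-\max_{Q\cap\Z^n}\ell\le\epsilon\Big(\max_Q\ell-\min_Q\ell\Big).
\]
\end{corollary}

With the volume algorithm of \cite{DFK}, this gives a randomized polynomial-time constant-factor approximation to the covering radius of any polytope, in all but an exponentially small fraction of its orientations. In the worst case, computing the covering radius is $\Pi_2$-hard even for parallelepipeds \cite{HR}.

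Our last result concerns $0/1$ points. Here the standard Gaussian measure $\gamma$ takes the place of volume.

\begin{theorem}\label{thm:binary}
There are absolute constants $c,C,n_0>0$ with the following property. Let $n\ge n_0$, and let $K\subseteq\R^n$ be a closed convex set with $\gamma(K)\ge e^{-cn}$. With probability at least $1-3e^{-n/200}$, the set $x_0+C\,UK$ contains a point of $\{0,1\}^n$ for all $x_0\in[1/4,3/4]^n$ simultaneously.
\end{theorem}

\subsection{The Fourier Connection}
Write $\hat f(\xi)=\int f(x)e^{-2\pi i\xi\cdot x}dx$, and let $\Lambda^*$ be the dual lattice. Theorem \ref{thm:lattice} comes from the following deterministic criterion.

\begin{prop}\label{prop:criterion}
Let $K$ be a convex body, $\Lambda$ a full-rank lattice and $\mu=\mu(B,\Lambda)$. Suppose that a bounded probability density $f$ supported on $K/4$ satisfies, for some $T>0$,
\[
\sum_{k\in\Lambda^*,\ |k|>T}|\hat f(k)|^2<e^{-\pi^2T\mu}.
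\]
Then $K+\Lambda=\R^n$.
\end{prop}

The usual Fourier argument bounds the sum over \emph{all} nonzero $k$. It concludes that a body covers more than half of the torus $\R^n/\Lambda$. Any two sets of measure more than half intersect, so twice the body covers everything \cite{Rogers}.

Under our hypothesis we only know that $f*f$, reduced modulo $\Lambda$, is extremely close to a trigonometric polynomial of low degree. Its support may be an exponentially small part of the torus. We show that two such supports must nevertheless intersect, since otherwise the product of the two polynomials would be smaller everywhere than their degree allows.

\section{Preliminaries}
\subsection{Related Work}
Banaszczyk and Szarek \cite{BS} showed that every closed convex set with $\gamma(K)\ge1/2$ satisfies $K+\Z^n=\R^n$. For polytopes with $m$ facets this gives a sufficient radius of $O(\sqrt{\log m})$. Kannan and Lov\'asz \cite{KL} bounded the covering radius from below using the volumes of all lattice projections. Reis and Rothvoss \cite{RR} proved that this bound is accurate to a factor $O(\log^3n)$; see \cite{LRR} for recent improvements. That comparison loses a factor of order $\log n$ for some bodies \cite{KL}, so it cannot be used as a black box to obtain a constant.

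Volume is known to suffice when the lattice is drawn from the Haar--Siegel measure on all lattices of determinant one. Str\"ombergsson \cite{Strom} showed that volume $1.76^n$ is enough, and Ordentlich, Regev and Weiss \cite{ORW} reduced this to a polynomial in $n$. The rotations of a fixed lattice form a null set for that measure, so these results do not apply to our model. Altschuler \cite{Alt} proved concentration for a broad class of Gaussian feasibility problems with permutation-symmetric constraints, without locating their thresholds in general.

For $\pm1$ points, Banaszczyk \cite{Ban98} finds one in $5K$ when $\gamma(K)\ge1/2$. For symmetric $K$ with $\gamma(K)\ge e^{-cn}$, the method of Gluskin and Giannopoulos \cite{Glu,Gia} gives only a partial coloring. In a fixed orientation this is unavoidable, as an exponentially thin slab around $\{x_1=0\}$ shows. Theorem \ref{thm:binary} gives a full coloring in random orientation.

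\subsection{Standard Inequalities}
We write $Z,W$ for independent standard Gaussian vectors in $\R^n$. The events $|Z|>2\sqrt n$ and $\|G\|_{\rm op}>3\sqrt n$ each have probability at most $e^{-n/2}$ \cite{DS}. Stirling's formula gives
\begin{equation}\label{eq:stirling}
1\le (2\pi e/n)^n/v_n^2\le 4n.
\end{equation}
We also use that convolutions of log-concave functions are log-concave, and the following two classical results.

\begin{lemma}[Poisson inequality; {\cite[Chapter 6]{Boas}}]\label{lem:poisson}
Let $p\not\equiv0$ be an entire function with $|p(z)|\le Me^{b|\operatorname{Im}z|}$ for some $M,b\ge0$. For every nonreal $z$,
\[
\log|p(z)|\le |\operatorname{Im}z|\left(b+\frac1\pi\int_\R\frac{\log|p(t)|}{|t-z|^2}\,dt\right).
\]
\end{lemma}

\begin{lemma}[Reverse hypercontractivity; \cite{Borell,MORSS}]\label{lem:borell}
Let $|\rho|<1$ and $Z'=\rho Z+\sqrt{1-\rho^2}\,W$. For a measurable set $S\subseteq\R^n$ and a measurable function $\phi:\R^n\to[0,1]$,
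\[
\Pr(Z\in S,\ Z'\in S)\ge\gamma(S)^{2/(1-|\rho|)},\qquad
\E\log\E[\phi(Z')\mid Z]\ge\frac{\log\E\phi(Z)}{1-\rho^2}.
\]
\end{lemma}
These are the two-function inequality with both exponents $1-|\rho|$, and the one-function inequality with exponents $0$ and $1-\rho^2$ combined with $\phi^{1-\rho^2}\ge\phi$.

\section{Covering radius in random orientation}
In this section we prove Proposition \ref{prop:criterion} and Theorem \ref{thm:lattice}.

\medskip\noindent{\bf Implications of known bounds.}
Averaging $|\hat f|^2$ over rotations and dilations is a standard device in lattice point counting and geometric discrepancy \cite{Kendall,Beck}. The difficulty is the low frequencies. For a Gaussian density of standard deviation $s$,
\[
\sum_{k\in\Z^n\setminus\{0\}}|\hat f(k)|^2\ge\big(1+2e^{-4\pi^2s^2}\big)^n-1 .
\]
This is exponentially large for constant $s$, and rotation does not change it. Making it small costs a factor $\sqrt{\log n}$ in the radius.

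\medskip\noindent{\bf Our Strategy.}
We cut the spectrum at $T=\Theta(n/\mu)$. Beyond this radius the density of $\Lambda^*$ can be bounded in terms of $\mu$ alone. Plancherel's identity then bounds the expected high-frequency sum by $(O(\mu/r))^n$, whatever the shape of the body. The low frequencies cost only a factor $e^{O(n)}$, which a constant dilation absorbs.

\subsection{Products of band-limited functions}
A function $P$ on $\R^n$ has \emph{bandwidth} $T$ if $P(x)=\int e^{2\pi i\xi\cdot x}d\nu(\xi)$ for a finite complex measure $\nu$ supported on $TB$. The next lemma is an analogue of the classical inequalities of Kneser, Gelfond and Mahler for products of polynomials; see \cite{BE}. Its bounds do not involve the dimension.

\begin{lemma}\label{lem:product}
Let $P_1,P_2$ have bandwidth $T$ and satisfy $|P_1|,|P_2|\le1$ on $\R^n$. Let $d,\theta>0$, and suppose $|P_1(a_1)|,|P_2(a_2)|\ge\theta$ for points with $|a_1-a_2|\le d$. Then
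\[
\sup_{\R^n}|P_1P_2|\ge\theta^{\pi^2}e^{-2\pi^2Td}.
\]
If $\theta=1$, then $\sup_{\R^n}|P_1P_2|\ge e^{-\pi^2Td}$.
\end{lemma}
\begin{proof}
Write $a_2=a_1+d'v$ with $|v|=1$ and $0\le d'\le d$. The functions $p_i(z)=P_i(a_1+zv)$ are entire and satisfy the hypothesis of Lemma \ref{lem:poisson} with $b=2\pi T$. On the real line put $u_i=-\log|p_i|\ge0$.

Fix $R>0$. For $|z|=R$ we have $|t-z|\le|t|+R$, and the average of $|\operatorname{Im}z|$ over this circle is $2R/\pi$. The sub-mean value inequality for $\log|p_1|$, followed by Lemma \ref{lem:poisson}, gives
\[
\log\theta\le\frac1{2\pi}\int_0^{2\pi}\log|p_1(Re^{i\alpha})|\,d\alpha
\le\frac{2R}{\pi}\left(2\pi T-\frac1\pi\int_\R\frac{u_1(t)}{(|t|+R)^2}\,dt\right).
\]
The same argument applies to $p_2$ on the circle centered at $d'$. Hence both
\[
\int_\R\frac{u_1(t)}{(|t|+R)^2}\,dt\quad\text{and}\quad\int_\R\frac{u_2(t)}{(|t-d'|+R)^2}\,dt
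\]
are at most $2\pi^2T+\frac{\pi^2}{2R}\log\frac1\theta$. The minimum of the two weights is $(|t-d'/2|+d'/2+R)^{-2}$, whose integral is $4/(d'+2R)$. Integrating $u_1+u_2$ against this minimum yields
\[
\inf_{t\in\R}\,\big(u_1(t)+u_2(t)\big)\le\pi^2(d+2R)\left(T+\frac1{4R}\log\frac1\theta\right).
\]
Take $R=d/2$ for the first claim. For the second, let $R\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Let $\eta$ denote the sum in the hypothesis, and define
\[
F(y)=\det\Lambda\sum_{z\in\Lambda}(f*f)(y+z),\qquad
P(y)=\sum_{k\in\Lambda^*,\ |k|\le T}\hat f(k)^2e^{2\pi ik\cdot y}.
\]
The function $F$ is continuous and $\Lambda$-periodic, and it vanishes outside $K/2+\Lambda$. Its Fourier coefficients $\hat f(k)^2$ are absolutely summable, so $|F-P|\le\eta$ everywhere. The mean of $P$ is $1$, so $S:=\max|P|\ge1$. Let the maximum be attained at $a_1$.

Fix $x\in\R^n$, and put $P_1(y)=P(y)/S$ and $P_2(y)=P(x-y)/S$. We have $|P_2|=1$ on the coset $x-a_1+\Lambda$, and this coset has a point $a_2$ within distance $\mu$ of $a_1$. Since $\eta<e^{-\pi^2T\mu}$, Lemma \ref{lem:product} with $\theta=1$ gives a point $y$ with $|P_1(y)P_2(y)|>\eta$.

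Both factors have modulus at most $1$ and $S\ge1$. So $|P(y)|>\eta$ and $|P(x-y)|>\eta$. Hence $F(y)$ and $F(x-y)$ are nonzero, and both $y$ and $x-y$ lie in $K/2+\Lambda$. By convexity, $x\in K+\Lambda$.
\end{proof}

\subsection{Bounding the high frequencies}
We first count dual lattice points, using Gaussian sums in the manner of Banaszczyk \cite{Ban93}. Let $N(t)=|\Lambda^*\cap tB|$.

\begin{lemma}\label{lem:count}
For all $t\ge T>0$, we have $N(t)\le e^{2\pi T\mu}(t/T)^n$.
\end{lemma}
\begin{proof}
Let $\varphi_s$ be the density of $N(0,s^2I)$. By Poisson summation,
\[
\Theta(x):=\det\Lambda\sum_{z\in\Lambda}\varphi_s(x+z)=\sum_{k\in\Lambda^*}e^{-2\pi^2s^2|k|^2}e^{2\pi ik\cdot x}.
\]
The second expression gives $\Theta(0)\ge N(t)e^{-2\pi^2s^2t^2}$. Pairing $z$ with $-z$ in the first gives $\Theta(x)\ge e^{-|x|^2/(2s^2)}\Theta(0)$.

The Voronoi cell $V$ of $\Lambda$ is convex, contains $0$ and lies in $\mu B$. The mean of $\Theta$ over $V$ is $1$. Keeping only the integral over $\lambda V$, where $\lambda=T/t\le1$, we obtain
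\[
1\ge\lambda^n e^{-\lambda^2\mu^2/(2s^2)}\,N(t)\,e^{-2\pi^2s^2t^2}.
\]
For $s^2=\lambda\mu/(2\pi t)$, each of the two exponentials equals $e^{-\pi T\mu}$.
\end{proof}

The next lemma is the only step of Theorem \ref{thm:lattice} that uses randomness. It needs only the law of the image of one vector at a time.

\begin{lemma}\label{lem:spread}
Let $K,\Lambda,r,\mu$ be as in Theorem \ref{thm:lattice}. Let $L$ be a random $n\times n$ matrix that is invertible on an event $\mathcal E$. Suppose that for every unit vector $u$ and every Borel set $S$,
\[
\Pr\big(\mathcal E\text{ and }L^\top u\in S\big)\le\frac{\kappa}{v_n}\int_{S\cap2B}|\xi|\,d\xi .
\]
Then
\[
\Pr\big(\mathcal E\text{ and }LK+\Lambda\ne\R^n\big)\le12n^2\kappa\left(\frac{(4+2\pi)\mu}{r}\right)^n.
\]
\end{lemma}
\begin{proof}
Let $f$ be the uniform density on $K/4$. By Plancherel's identity, $\int|\hat f|^2=4^n/(v_nr^n)$. On $\mathcal E$, the uniform density on $LK/4$ has Fourier transform $k\mapsto\hat f(L^\top k)$. Put
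\[
\eta=\one_{\mathcal E}\sum_{k\in\Lambda^*,\ |k|>T}|\hat f(L^\top k)|^2,\qquad M=e^{2\pi T\mu}T^{-n},
\]
with $T$ to be chosen. For $k\ne0$, the hypothesis with $u=k/|k|$ and a change of variables give
\[
\E\big[\one_{\mathcal E}|\hat f(L^\top k)|^2\big]\le\frac{\kappa}{v_n}\,|k|^{-n-1}\int_{|\xi|\le2|k|}|\xi|\,|\hat f(\xi)|^2d\xi .
\]
For $R\ge T$, Lemma \ref{lem:count} gives
\[
\sum_{k\in\Lambda^*,\ |k|\ge R}|k|^{-n-1}\le(n+1)\int_R^\infty N(t)\,t^{-n-2}dt\le\frac{(n+1)M}{R}.
\]
We sum over $k$, exchange the sum and the integral, and apply this with $R=\max(T,|\xi|/2)$. The result is
\[
\E\eta\le\frac{2(n+1)\kappa M}{v_n}\int|\hat f|^2=\frac{2(n+1)\kappa M\,4^n}{v_n^2\,r^n}.
\]

By Proposition \ref{prop:criterion}, the event to be bounded implies $\eta\ge e^{-\pi^2T\mu}$. Choose $T=n/((\pi^2+2\pi)\mu)$. By Markov's inequality, its probability is at most
\[
\frac{2(n+1)\kappa}{v_n^2}\left(\frac{4e}{Tr}\right)^n
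=2(n+1)\kappa\cdot\frac{(2\pi e/n)^n}{v_n^2}\cdot\left(\frac{(4+2\pi)\mu}{r}\right)^n.
\]
We conclude using \eqref{eq:stirling} and $8n(n+1)\le12n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Translating $K$ does not affect covering, so assume $0\in K$.

1. Let $\lambda$ be independent of $U$, with density $(n+1)\lambda^n$ on $(0,1]$, and set $L=\lambda U$. For a unit vector $u$, the vector $L^\top u$ has density $\frac{n+1}{nv_n}|\xi|$ on $B$. So Lemma \ref{lem:spread} applies with $\kappa=2$ and $\mathcal E$ the sure event. Since $LK\subseteq UK$, the claim follows.

2. Let $\mathcal E$ be the event $\|G\|_{\rm op}\le3\sqrt n$, which fails with probability at most $e^{-n/2}$. On $\mathcal E$, we have $1/2\le|L^\top u|\le3/2$ for all unit vectors $u$. For fixed $u$, the vector $L^\top u$ is Gaussian with covariance $(\tau^2/n)I$. By \eqref{eq:stirling}, its density is at most
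\[
\left(\frac{n}{2\pi\tau^2}\right)^{n/2}\le\frac{(\sqrt e/\tau)^n}{v_n}.
\]
So Lemma \ref{lem:spread} applies with $\kappa=2(\sqrt e/\tau)^n$. Finally, $(4+2\pi)\sqrt e<17$.
\end{proof}

\section{Feasibility over $0/1$ points}
A sum of $0/1$ vectors need not be a $0/1$ vector, so the previous argument does not apply directly. We split the coordinates into two halves, build one function from each half, and apply Lemma \ref{lem:product} to the pair. We make no attempt to optimize constants. Set
\[
\delta=10^{-5},\quad\beta=10^{-15},\quad c=\beta^2,\quad
\sigma^2=\frac{4\beta}{1-\beta},\quad s=\frac{\sigma}{\sqrt{\pi/2+\delta^2}},\quad C=\frac{4\sqrt{1+\beta}}{s}.
\]

\begin{lemma}\label{lem:test}
Let $K$ be a closed convex set with $\gamma(K)\ge e^{-cn}$. There is a continuous integrable function $H:\R^n\to[0,1]$ that vanishes outside $CK/2$, satisfies $\int|\hat H|\le1$, and has the following property. For every orthogonal $U$, and every random vector $X$, independent of $W$, with independent mean-zero coordinates in $[-1,1]$,
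\[
\E\,H\big(U^\top(X+\delta W)\big)\ge e^{-n/10^4}.
\]
\end{lemma}
\begin{proof}
Let $K'=\sqrt{1+\beta}\,K$ and $g=\sqrt{\varphi_1}\,\one_{K'}$. Define $h=g*g$ and $H(y)=h(sy)$. Then $H$ is continuous, integrable and log-concave, and it vanishes outside $2K'/s=CK/2$. Also $\int|\hat H|=\int|\hat g|^2=\gamma(K')\le1$, so $0\le H\le1$.

Substituting $y/2+w$ for the variable in the convolution gives
\[
h(y)=e^{-|y|^2/8}\Pr\big(y/2+W\in K',\ y/2-W\in K'\big).
\]
We integrate this against $N(0,\sigma^2I)$ and absorb the factor $e^{-|y|^2/8}$ into the Gaussian density:
\[
\E h(\sigma Z)=(1-\beta)^{n/2}\Pr\big(\sqrt\beta Z+W\in K',\ \sqrt\beta Z-W\in K'\big).
\]
The vectors $(\sqrt\beta Z\pm W)/\sqrt{1+\beta}$ are standard Gaussians with correlation $-(1-\beta)/(1+\beta)$. The first inequality of Lemma \ref{lem:borell} gives
\[
\E h(\sigma Z)\ge(1-\beta)^{n/2}\gamma(K)^{(1+\beta)/\beta}\ge e^{-3\beta n}.
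\]

Now let $\psi(x)=\E H(U^\top(x+\delta W))$, a positive log-concave function. Apply the second inequality of Lemma \ref{lem:borell} to $\phi(z)=h(\sigma U^\top z)$, with $\rho>0$ and $1-\rho^2=\delta^2/(\pi/2+\delta^2)\ge\delta^2/2$. This gives
\[
\E\log\psi\big(\sqrt{\pi/2}\,Z\big)\ge-6\beta n/\delta^2\ge-n/10^4 .
\]

To pass from $Z$ to $X$, round each $X_j$ independently to a sign with conditional mean $X_j$. Multiply that sign by the absolute value of an independent standard Gaussian. This produces a standard Gaussian vector $Z$ with $\E[\sqrt{\pi/2}\,Z\mid X]=X$. Two applications of Jensen's inequality give
\[
\log\E\psi(X)\ge\E\log\psi(X)\ge\E\log\psi\big(\sqrt{\pi/2}\,Z\big)\ge-n/10^4.\qedhere
\]
\end{proof}

For $J\subseteq[n]$, define $w_J(\xi)=\prod_{j\in J}\big(1-\tfrac34\sin^2\pi\xi_j\big)^{1/2}$.

\begin{lemma}\label{lem:decay}
Let $n\ge20$, $|J|\ge n/10$ and $t\ge\sqrt n$. For a uniformly random unit vector $u$, we have $\E w_J(tu)\le\frac{10}9e^{-n/100}$.
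\end{lemma}
\begin{proof}
Keep only $k=\lfloor n/10\rfloor$ of the factors, and note that $n-k-2\ge0.8n$. The joint density of the corresponding coordinates of $u$ is
\[
\frac{\Gamma(n/2)}{\pi^{k/2}\Gamma((n-k)/2)}\,(1-|v|^2)_+^{(n-k-2)/2}\le\left(\frac n{2\pi}\right)^{k/2}e^{-0.4n|v|^2}.
\]
The right side is $(5/4)^{k/2}$ times the density of $N(0,\frac5{4n}I_k)$. A centered Gaussian $Y$ of variance at least $1$ has $\E\sin^2\pi Y\ge(1-e^{-2\pi^2})/2\ge0.49$. By Cauchy--Schwarz in each coordinate,
\[
\E w_J(tu)\le\big(\tfrac54(1-\tfrac34\cdot0.49)\big)^{k/2}\le0.9^k\le\tfrac{10}9e^{-n/100}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:binary}]
Take $H$ from Lemma \ref{lem:test}. Partition $[n]$ into sets $J_1,J_2$ of size at least $\lfloor n/2\rfloor$, and put
\[
\eta_i=\int_{|\xi|>\sqrt n}|\hat H(U^\top\xi)|\,w_{J_i}(\xi)\,d\xi=\int_{|\xi|>\sqrt n}|\hat H(\xi)|\,w_{J_i}(U\xi)\,d\xi .
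\]
By Lemma \ref{lem:decay} and Markov's inequality, $\eta_1,\eta_2\le e^{-n/200}$ with probability at least $1-3e^{-n/200}$. This event does not depend on the center. Fix such a $U$ and any $x_0\in[1/4,3/4]^n$.

Let $x\in\{0,1\}^n$ have independent coordinates and mean $x_0$. Let $X_i$ be $x-x_0$ with the coordinates outside $J_i$ set to zero. Since $|1-q+qe^{2\pi it}|^2=1-4q(1-q)\sin^2\pi t$, we have $|\E e^{2\pi i\xi\cdot X_i}|\le w_{J_i}(\xi)$. Define
\[
F_1(y)=\E H\big(U^\top(X_1+y)\big),\qquad F_2(y)=\E H\big(U^\top(X_2-y)\big).
\]
Expand $H$ by Fourier inversion, and let $P_i$ be the part of $F_i$ coming from frequencies $|\xi|\le\sqrt n$. Then $P_i$ has bandwidth $\sqrt n$, and everywhere
\[
|P_i|\le1,\qquad|F_i-P_i|\le\eta_i\le e^{-n/200}.
\]

Lemma \ref{lem:test} gives $\E F_i(\delta W)\ge e^{-n/10^4}$. Since $F_i\le1$, there is a point $a_i$ with $|a_i|\le2\delta\sqrt n$ and $F_i(a_i)\ge e^{-n/10^4}-e^{-n/2}$. For large $n$, it follows that $|P_i(a_i)|\ge\theta:=\frac12e^{-n/10^4}$. By Lemma \ref{lem:product} with $d=4\delta\sqrt n$, again for large $n$,
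\[
\sup|P_1P_2|\ge\theta^{\pi^2}e^{-8\pi^2\delta n}\ge2^{-10}e^{-n/500}>e^{-n/200}.
\]

Hence $F_1(y)$ and $F_2(y)$ are both nonzero at some point $y$. So there are values of $X_1$ and $X_2$ for which $X_1+y$ and $X_2-y$ both lie in $C\,UK/2$. These values involve disjoint coordinates, so they come from a single $x\in\{0,1\}^n$. By convexity, $x-x_0=X_1+X_2\in C\,UK$.
\end{proof}

\section{Volume for integer infeasibility}\label{sec:lower}
The matching bounds follow from first moments.

\begin{lemma}\label{lem:lower}
\begin{enumerate}
\item Let $Q$ be a convex body and $x_0$ uniform in $[0,1)^n$. Then $x_0+Q$ contains an integer point with probability at most $\vol(Q)$.
\item Let $K$ be a closed convex set containing $0$, and $x_0=(1/2,\ldots,1/2)$. Then $x_0+UK/4$ contains a $0/1$ point with probability at most $2^{n+1}\gamma(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In part 1, the expected number of integer points is $\vol(Q)$. In part 2, each $0/1$ point is feasible with probability $q=\Pr(2\sqrt n\,u\in K)$, where $u$ is a uniformly random unit vector. Since $K$ is convex and contains $0$, we have $\gamma(K)\ge q\Pr(|Z|\le2\sqrt n)\ge q/2$. A union bound completes the proof.
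\end{proof}

We now justify the tightness claims made in the introduction.

\medskip\noindent{\bf The constant.}
A ball of radius less than $\sqrt n/2$ centered at $(1/2,\ldots,1/2)$ has no integer point in any orientation. Its volume can be $(\sqrt{\pi e/2}-o(1))^n$.

\medskip\noindent{\bf The failure probability.}
Let $K_R=[-1/8,1/8]\times RB^{n-1}$, where $B^{n-1}$ is the unit ball of $\R^{n-1}$. If $L^\top e_1=(w_1,w')$, the width of $LK_R$ in direction $e_1$ is $|w_1|/4+2R|w'|$. When this is less than $1$, some translate of $LK_R$ misses $\Z\times\R^{n-1}$. For $L=U$ this holds whenever $|w'|\le1/(4R)$. For $R\ge1$, that event has probability at least $c_nR^{-(n-1)}=c_n'/\vol(K_R)$, where $c_n,c_n'>0$ depend only on $n$.

\medskip\noindent{\bf The perturbation size.}
Take $R=1/(10\tau)$ and $\Lambda=\Z\times n^{-1/2}\Z^{n-1}$, so that $\mu\le1$. If $L=I+\tau G/\sqrt n$ and $\|G\|_{\rm op}\le3\sqrt n$, the width above is at most $3/8+6R\tau<1$. So $LK_R$ fails to cover with probability at least $1-e^{-n/2}$. Yet $K_R$ contains an ellipsoid of volume radius $(R^{n-1}/8)^{1/n}$, which is at least $1/(20\tau)$ when $\tau\ge2^{-n}$.

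\section{Proof of Theorem \ref{thm:main} and its consequences}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\mu(B,\Z^n)=\sqrt n/2$. By \eqref{eq:stirling},
\[
\left(\frac{(4+2\pi)\sqrt n}{2r}\right)^n=\frac{\big((2+\pi)\sqrt n\big)^nv_n}{\vol(K)}\le\frac{\big((2+\pi)\sqrt{2\pi e}\big)^n}{\vol(K)}\le\frac{22^n}{\vol(K)}.
\]
So part 1 follows from Theorem \ref{thm:lattice}. Part 2 is the first part of Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:apps}]
A body that covers space has volume at least $1$, so $\mu(UK,\Z^n)\ge\epsilon/25$. The body $\epsilon K$ has volume $25^n$. By Theorem \ref{thm:main}, $\epsilon UK+\Z^n=\R^n$ with the stated probability.

Assume this event and $\epsilon\le1$. Then $\epsilon Q$ contains a measurable set $D$ with exactly one point in each coset of $\Z^n$, and $\vol(D)=1$. The sets $z+D$ for $z\in Q\cap\Z^n$ are disjoint subsets of $(1+\epsilon)Q$. This gives the upper bound on the count.

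For each $y\in(1-\epsilon)Q$, the set $y+D\subseteq Q$ contains an integer point. So the sets $z-D$ for $z\in Q\cap\Z^n$ cover $(1-\epsilon)Q$, which gives the lower bound. Finally, let $x^*$ maximize $\ell$ on $Q$. The set $(1-\epsilon)x^*+\epsilon Q\subseteq Q$ contains an integer point, whose value is at least $(1-\epsilon)\max_Q\ell+\epsilon\min_Q\ell$.
\end{proof}

The second remark after Theorem \ref{thm:main} used a known volume estimate, due to Gluskin \cite{Glu} among others. We include the short proof to fix the constant.

\begin{lemma}\label{lem:facets}
A polyhedron with $m\ge n$ constraints that contains a ball of radius $R=30\sqrt{\log(2m/n)}$ contains a convex body of volume $26^n$.
\end{lemma}
\begin{proof}
After a translation, the polyhedron contains $Q=\{x:|a_i\cdot x|\le R\ \text{for all }i\in[m]\}$, where the $a_i$ are its unit normals. A vector drawn from $N(0,450I)$ violates each of these conditions with probability at most $e^{-R^2/900}=n/(2m)$. By \v{S}id\'ak's inequality \cite{Sidak}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So the vector lies in $Q$ with probability at least $(1-n/(2m))^m\ge2^{-n}$. Its density is at most $(900\pi)^{-n/2}$, and hence $\vol(Q)\ge(15\sqrt\pi)^n>26^n$. Now intersect $Q$ with a ball of suitable radius.
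\end{proof}

\section{Open Questions}
We have not determined the best constant in Theorem \ref{thm:lattice}. Can $4+2\pi$ be replaced by $1+o(1)$, so that the ball is asymptotically extremal for every lattice? For $\Z^n$ this would say that volume radius $(1/2+o(1))\sqrt n$ suffices. Similarly, for symmetric $K$, can the exponent $c$ in Theorem \ref{thm:binary} be taken arbitrarily close to $\log2$ at the center $(1/2,\ldots,1/2)$, at the cost of a larger $C$?

Our proofs establish existence only. For a thin slab, Theorem \ref{thm:binary} solves random number partitioning to exponential precision, a task for which there is evidence of hardness from worst-case lattice problems \cite{VV}. So an efficient algorithm in that generality is unlikely. Which geometric parameter of $K$ governs when an integer point of $x_0+UK$ can be found in polynomial time?

\end{document}
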